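\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\def\dep{\mathrm{dep}}\def\Gal{\mathrm{Gal}}\def\Ad{\mathrm{Ad}}\def\ad{\mathrm{ad}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Gr{\mathrm{Gr}}\def\Bun{\mathrm{Bun}}
\def\Spa{\operatorname{Spa}}\def\Spd{\operatorname{Spd}}\def\Spec{\operatorname{Spec}}
\def\Fr{\mathrm{Fr}}\def\spe{\mathrm{sp}}\def\res{\operatorname{res}}\def\ur{\mathrm{ur}}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\D{\mathbb{D}}\def\A{\mathbb{A}}
\def\bG{\mathbf{G}}\def\bT{\mathbf{T}}\def\bB{\mathbf{B}}\def\bN{\mathbf{N}}
\def\bH{\mathbf{H}}\def\bP{\mathbf{P}}\def\bQ{\mathbf{Q}}\def\bp{\mathbf{p}}
\def\fg{\mathfrak{g}}\def\ft{\mathfrak{t}}\def\fn{\mathfrak{n}}\def\fb{\mathfrak{b}}
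\def\fo{\mathfrak{o}}\def\fR{\mathfrak{R}}\def\se{\mathsf{e}}
\def\cO{\mathcal{O}}\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\cE{\mathcal{E}}
\def\cA{\mathcal{A}}\def\cS{\mathcal{S}}
\def\sL{\mathscr{L}}\def\sM{\mathscr{M}}\def\sN{\mathscr{N}}\def\sR{\mathscr{R}}
\def\sB{\mathscr{B}}\def\sZ{\mathscr{Z}}\def\sT{\mathscr{T}}

\begin{document}

\title[Depth in arbitrary residual characteristic]{Depth under the local Langlands correspondence in arbitrary residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a tamely ramified connected reductive group over a non-archimedean local field of any residual characteristic $p$. We prove that the depth of the Fargues--Scholze parameter of an irreducible representation $\pi$ is at most the depth of $\pi$, and we decide from a Moy--Prasad type of $\pi$ whether equality holds. Depth is preserved if $p$ is not a torsion prime of the dual group. For split groups this condition is also necessary. We deduce an unconditional depth-comparison for Weil restrictions of tame groups, and a bound for wildly ramified groups.
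\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of residual characteristic $p$, and let $G$ be a connected reductive $F$-group with dual group $G^\vee$. Fix a prime $\ell\ne p$. Write $\Pi(G,F)$ for the set of classes of irreducible smooth $\overline\Q_\ell$-representations of $G(F)$, and $\Phi(G,F)$ for the set of classes of semisimple $L$-parameters. Throughout,
\[
\lambda_G\colon \Pi(G,F)\longrightarrow\Phi(G,F)
\]
is the correspondence of Fargues and Scholze \cite{FS}. The depth of a parameter depends only on its restriction to wild inertia, so our results hold for every local Langlands correspondence that refines $\lambda_G$.

Suppose for a moment that $G$ is defined over a finite Galois extension $E$ of $F$. Let $M=\fR_{E/F}G$ be its Weil restriction and $\iota\colon G(E)\to M(F)$ the canonical isomorphism. Aubert and Plymen, with an appendix by Fintzen, proved that
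\begin{equation}\label{AP}
\dep(\lambda_M(\pi))=\varphi_{E/F}\big(\kappa_\pi\cdot e(E/F)\cdot\dep(\pi)\big)
\quad\text{if}\quad \dep(\lambda_G(\iota^*\pi))=\kappa_\pi\cdot\dep(\iota^*\pi),
\end{equation}
where $\varphi_{E/F}$ is the Hasse--Herbrand function \cite[Theorem 1.1]{AP}. This leaves the factor $\kappa_\pi$ undetermined. Our aim is to bound it, and to say exactly when it equals $1$.

Depth is preserved for tame tori \cite{Yu}, for inner forms of $\GL_n$ \cite{ABPS}, and for quasi-split classical groups when $p$ is large \cite{Oi}. It can drop for $\SL_n$ when $p$ divides $n$ \cite{ABPS}. For wild tori see \cite{MiPa,Mi}. For $\lambda_G$ itself there are results in depth zero \cite{DL,Co}, and a weak form of depth preservation over function fields \cite{GHS}. The strongest general theorem known to us is due to Cotner and Feng \cite[\S1.1]{CF}: $\lambda_G$ preserves depth if $G$ is tame and $p$ does not divide the order of the Weyl group. Their proof uses Yu's construction of supercuspidal representations. Work of Eteve, Gaitsgory, Genestier and V.~Lafforgue cited in \cite{EX}, which we have not seen, may bear on the case of equal characteristic.

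Let $G$ be tame, that is, split by a tamely ramified extension. A representation of depth $r>0$ contains a Moy--Prasad type $(x,X)$, with $X\in\fg^*(F)_{x,-r}$. The leading term of $X$ is a linear form $\overline X$ on the Lie algebra of the split form $\bG$ of $G$ over $k=\overline{\mathbb F}_p$; see \eqref{Xbar}. We call $\overline X$ \emph{nilpotent} if $0$ lies in the closure of its $\bG(k)$-orbit. This can happen for a nondegenerate type, because nondegeneracy refers only to the reductive quotient at $x$. For a simple supercuspidal representation of $\GL_p$, the form $\overline X$ is a matrix whose $p$-th power is a nonzero scalar. It is not nilpotent, but its restriction to $\mathfrak{sl}_p$ is.

Our main result is the following.

\begin{thm}\label{main}
Let $G$ be tame and let $\pi\in\Pi(G,F)$. Then
\begin{enumerate}
\item[(i)] $\dep(\lambda_G(\pi))\le\dep(\pi)$;
\item[(ii)] if $r=\dep(\pi)>0$ and $\pi$ contains the type $(x,X)$ of depth $r$, then $\dep(\lambda_G(\pi))=\dep(\pi)$ if and only if $\overline X$ is not nilpotent.
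\end{enumerate}
\end{thm}

There is no hypothesis on $p$ or on the characteristic of $F$. Chen, DeBacker and Tsai \cite{CDT} conjectured that the semisimple part of $\overline X$ determines the restriction of the parameter to $W_F^r$. Theorem~\ref{main} is what their conjecture predicts about depth.

\begin{thm}\label{primes}
Let $G$ be tame.
\begin{enumerate}
\item[(i)] If the denominator of $\dep(\pi)$ is prime to $p$, then $\dep(\lambda_G(\pi))=\dep(\pi)$.
\item[(ii)] If $p$ is not a torsion prime of $G^\vee$, then $\lambda_G$ is depth-preserving.
\item[(iii)] If $G$ is split and $p$ is a torsion prime of $G^\vee$, then $\lambda_G$ is not depth-preserving.
\end{enumerate}
\end{thm}

For example, depth is preserved for $\mathrm{SO}_{2n+1}$ for every $p$, for $\mathrm{Sp}_{2n}$ and $\mathrm G_2$ exactly when $p\neq2$, and for $\mathrm E_8$ exactly when $p\ge7$.

Thus in \eqref{AP} we have $\kappa_\pi\le1$ for every tame $G$ and every $\pi$ of positive depth, and we know when $\kappa_\pi=1$ (Theorem~\ref{weil}). The resulting Hasse--Herbrand bound extends to wild groups which are not Weil restrictions (Theorem~\ref{wild}). That extension loses precision in small depth, and it omits ramified odd unitary groups when $p=2$. We do not compute the depth of the parameter when $\overline X$ is nilpotent, nor the conjugacy class of its restriction to $W_F^r$.

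The proofs use no construction of representations. In section~\ref{sec:disc} we detect the ramification group $W^s$ by monodromy over a disc of points of the Fargues--Fontaine curve, and we solve a gluing problem for $G$-bundles with sharp estimates. In section~\ref{sec:upper} we move the leg of a shtuka across this disc while carrying its level structure along. This gives the upper bounds. In section~\ref{sec:equal} we show that a non-nilpotent $\overline X$ produces Artin--Schreier monodromy over the disc. Section~\ref{sec:app} contains the applications.

Measuring ramification by the splitting of coverings near a point is the method of Abbes and Saito \cite{AS}. The principle that a bounded level sees only a truncation of a shtuka underlies \cite{GL} and \cite{LH}.

\medskip
\textbf{Notation and conventions.}

Let $L/F$ be a finite Galois extension which splits $G$, chosen tame if $G$ is tame. Let $\Gamma$ be its Galois group, $e$ its ramification index, and $b$ its largest break in the lower numbering ($b=0$ if $L/F$ is tame). Let $\varpi$ be a uniformizer of $L$, and normalize $v(\varpi)=1$. The residue fields $k_F\subset k_L\subset k$ have orders $q_F$ and $q$. Write $\breve L$ for the completion of $L^\ur$.

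The depth of a representation is that of \cite{MP1,MP2}, and filtrations over a field are indexed by the normalized valuation of that field. As in \cite{AP}, the depth of a parameter is the infimum of the $r\geq 0$ such that its class is inflated from $W_F/W_F^{r+}$. For tame $G$ this means that its cocycle is trivial on $W_F^{r+}$. For $s>b$ we have $W_L^s=W_F^{\varphi_{L/F}(s)}$.

Let $\bG\supset\bB=\bT\bN$ be the Chevalley model of $G_L$, with Lie algebras $\fg,\fb,\ft,\fn$. Let $(\se_i)$ be a basis of $\fg$ made of the Chevalley root vectors $\se_\alpha$ and a basis of $X_*(\bT)$. Let $x$ be a $\Gamma$-fixed rational point of the building $\sB(G,L)$. We arrange that $x$ lies in the apartment of $\bT$, and view it in $X_*(\bT)\otimes\Q$. Put $c_i=\alpha(x)$ if $\se_i=\se_\alpha$, and $c_i=0$ otherwise.

Let $s\in\Q_{>0}$, and let $X\in\fg^*(F)$ lie in $\fg^*(L)_{x,-s}$, that is, $v\langle X,\se_i\rangle\ge c_i-s$ for all $i$. Define $\overline X\in\fg^*(k)$ by
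\begin{equation}\label{Xbar}
\langle\overline X,\se_i\rangle=
\begin{cases}\varpi^{s-c_i}\langle X,\se_i\rangle \bmod\varpi&\text{if }s-c_i\in\Z,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Let $\exp(\sum z_i\se_i)$ be the product, in a fixed order, of the root elements $u_\alpha(z_\alpha)$ and the toral elements $\se_i(1+z_i)$, and let $\log$ be the inverse map. For $\sigma>0$ let $\fg_\sigma$ be the analytic polydisc $\{v(z_i)+c_i\ge\sigma\}$, and put $G_\sigma=\exp\fg_\sigma$. This is a $\Gamma$-stable analytic subgroup with $G_\sigma(L)=G(L)_{x,\sigma}$. The map $\log$ induces a $\Gamma$-equivariant isomorphism $G_\sigma/G_{2\sigma}\simeq\fg_\sigma/\fg_{2\sigma}$. Set
\[
\theta(g)=\langle X,\log g\rangle,\qquad J_s=G(F)\cap G(L)_{x,s},\qquad J_X=\{g\in J_s: v(\theta(g))>0\}.
\]

Suppose that $G$ is tame and $s=er$. Then $\sB(G,L)^\Gamma=\sB(G,F)$, $J_s=G(F)_{x,r}$ and $\fg^*(F)\cap\fg^*(L)_{x,-s}=\fg^*(F)_{x,-r}$; see \cite[\S1]{CDT}. Fix a nontrivial character $\psi$ of $k_F$. The characters of $G(F)_{x,r}/G(F)_{x,r+}$ are the $\chi_X=\psi\circ\theta$. We say that $\pi$ \emph{contains the type $(x,X)$ of depth $r$} if it contains $\chi_X$. Depths are rational and are attained at rational points \cite{MP1}, and we consider only such points.

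For diamonds and their cohomology we refer to \cite{Sch}. Tate twists are omitted, since inertia acts trivially on them.

\section{Ramification groups and discs in the Fargues--Fontaine curve}\label{sec:disc}

In this section and the next, $G$ need not be tame. Fix $x$, $s$ and $X$ as above, with $s>b$. Choose a rational number $\delta$ such that
\[
0<\delta\le\tfrac12\min(1,s-b),\qquad G(L)_{x,s-\delta/4}=G(L)_{x,s},
\]
and put $\tau=s-\delta$. Then $\tau-b\ge\delta$.

Let $C$ be a completed algebraic closure of $k(\!(u)\!)$, with compatible rational powers of $u$. Let $S=\Spa(R,R^+)$ be affinoid perfectoid over $C$. Give $R$ its spectral valuation $v$, with $v(u)=1$. Put
\[
\cY_S=\Spa W_{\fo_L}(R^+)\smallsetminus\{\varpi[u]=0\},\qquad \cX_{S,L}=\cY_S/\Fr^\Z,
\]
where $\Fr$ is the $q$-Frobenius. The curve of $F$ is $\cX_S=\cX_{S,L}/\Gamma$. An element of $\Gamma$ which induces the $q_F^i$-th power on $k_L$ acts by $[z]\mapsto[z^{q_F^i}]$ on Teichm\"uller lifts. At a rank one point of $\cY_S$ we normalize $v(\varpi)=1$ and put $\rho=v([u])$. Inequalities for valuations of functions are meant at all rank one points.

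\smallskip
\textsc{The moving leg.} Let $U$ be the closed perfectoid unit disc over $C$, with coordinate $a$. The primitive element
\[
\xi_a=\varpi-[u]-[u^{1+s}a]
\]
defines an untilt $U^\sharp$, hence a map $U\to\Spd\breve L$.

\begin{lem}\label{ram}
A finite Galois extension $L'/\breve L$ pulls back to a split covering of $U$ if and only if $W_L^s$ fixes $L'$.
\end{lem}

\begin{proof}
Let $\Sigma=\Gal(L'/\breve L)$ and let $s'$ be its largest upper break. If $s'>s$, the subdisc $v(a)\ge s'-s$ is the disc attached to $s'$. So we may assume $s'\le s$.

Let $f$ be the Eisenstein polynomial of a uniformizer of $L'$, and $z$ a root of $f$ in the untilt $C^\sharp$ at $a=0$. By \cite[IV \S3, Lemma 3]{Ser} there is a rational $c>0$ with $\sum_{\gamma\in\Sigma}\min(c,v(\gamma z-z))=1+s$, and $v(\gamma z-z)\ge c$ exactly when $\gamma\in\Sigma^s$. Hence $f(z+(u^c)^\sharp Z)/(u^{1+s})^\sharp$ has integral coefficients. The roots of its reduction $Q\in k[Z]$ are the classes of $(\gamma z-z)/(u^c)^\sharp$ for $\gamma\in\Sigma^s$. Since $\Sigma^{s+}=1$, they are distinct and form a group \cite[IV \S2]{Ser}. So $Q$ is separable and additive, of degree $|\Sigma^s|$.

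Let $\tilde z\in W_{\fo_L}(\cO_C)$ be a Teichm\"uller element lifting $z$. Then $f(\tilde z)$ is divisible by $\xi_0$. The quotient is a unit, as one sees in $W_{\fo_L}(k)$. The other Taylor coefficients of $f$ at $\tilde z$ are congruent modulo $\xi_0$ to Teichm\"uller elements. On $U^\sharp$ we have $\xi_0=[u^{1+s}a]$. Therefore $f(\tilde z+[u^c]Z)/[u^{1+s}]$ is integral on $U^\sharp$, with reduction
\[
Q(Z)+c'a\in k[a^{1/p^\infty}][Z],\qquad c'\in k^\times.
\]
If $\Sigma^s=1$, Hensel's lemma gives a root, and the Galois covering splits. Conversely, if it splits, then the Hensel factor of degree $\deg Q$ has a root, so $Q(Z)=-c'a$ has a solution in $k[a^{1/p^\infty}]$. The largest exponent of $a$ in this solution is $1/\deg Q$, and the least nonzero one is $1$. Hence $\deg Q=1$.
\end{proof}

\textsc{The gluing disc.} Put $t=\xi_0/[u^{1+\tau}]$ and $t_a=\xi_a/[u^{1+\tau}]=t-[u^\delta a]$. Consider the affinoids $\D=\{|t|\le1\}$ and $\partial\D=\{|t|=1\}$ of $\cY_S$, on which $\rho=1$. Write $A=\cO(\D)$ and $A^+=\cO^+(\D)$. Then
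\begin{equation}\label{rings}
A^+/[u]=(R^+/u)[t],\qquad \cO^+(\partial\D)/[u]=(R^+/u)[t^{\pm1}],\qquad A^+/t_a=R^{\sharp+},
\end{equation}
where $a\in R^+$ and $R^\sharp$ is the untilt given by $\xi_a$. Indeed, the $[u]$-adic completion of $W_{\fo_L}(R^+)[t]/([u^{1+\tau}]t-\xi_0)$ is a ring of definition of $A$ with these quotients. It equals $A^+$ because $(R^+/R^{\circ\circ})[t]$ is reduced and integrally closed in $(R^\circ/R^{\circ\circ})[t]$. The same argument applies to $\partial\D$.

If $\gamma\ne1$ lies in the inertia subgroup of $\Gamma$, then $v(\xi_0)=v(\gamma\varpi-\varpi)\le1+b$ on $\gamma\D$. For $\gamma$ outside the inertia subgroup, $\rho\notin q^\Z$ on $\gamma\D$. So the discs $\gamma\D\subset\cX_{S,L}$ are disjoint, and $\D$ embeds in $\cX_S$. Define open subsets of $\cX_{S,L}$ by
\[
\cX^\circ=\cX_{S,L}\smallsetminus(\D\smallsetminus\partial\D),\qquad
\cX^{\circ\circ}=\bigcap_\gamma\gamma\cX^\circ,\qquad
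\Omega=\{\rho\in\tfrac32q_F^\Z\}.
\]
Here $\Omega$ is a $\Gamma$-stable finite union of affinoid circles.

\begin{lem}\label{linear}
Let $S$ be strictly totally disconnected, $\sigma\in\Q$, and $f\in\cO(\partial\D)$ with $v(f)\ge\sigma$. There is $h\in\cO(\cX^\circ)$ with the following properties.
\begin{enumerate}
\item[(a)] $v(h)\ge\sigma$ on $\cX^\circ$, $v(h)\ge\sigma+\delta$ on $\gamma\D$ for $\gamma\neq1$, and $v(h)\ge\sigma+\tau$ on $\Omega$.
\item[(b)] $v(f-h-f^+)\ge\sigma+\delta$ on $\partial\D$, for some $f^+\in A$ with $v(f^+)\ge\sigma$.
\item[(c)] Suppose $\sigma=-\tau$, and let $c\in R^\circ/R^{\circ\circ}$ be the coefficient of $t^{-1}$ in the reduction of $[u^\tau]f$. Then $v(h-[w_0])>0$ on $\{1<\rho<q\}$, for some $w_0\in R^\circ$ with $w_0^q-w_0\equiv-c$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{rings}, up to an error of valuation at least $\sigma+\delta$, the function $f$ is a finite sum of terms $[z]t^{-j}$ with $v(z)\ge\sigma$. Those with $j\le0$ make up $f^+$. So assume $f=[z]t^{-j}$ with $j\ge1$. Put $\beta=\sigma+j\tau$, $m=\lceil\beta\rceil$, $y=\varpi/[u]$, and
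\[
f'=y^mf=\varpi^m[zu^{(1+\tau)j-m}]\,\xi_0^{-j}.
\]
On $\partial\D$ we have $y=1+[u^\tau]t$, so $v(f'-f)\ge\sigma+\tau$ there. Wherever $q^n\rho>1$ we have
\begin{equation}\label{tail}
v(\Fr^nf')\ge\beta+(q^n\rho-1)(\beta+j-m),
\end{equation}
and $\beta+j-m>0$. So $\sum_{n\ge0}\Fr^nf'$ converges to a meromorphic function on $\cY_S$.

Next we solve $\Fr(w)-w=f'$, in the manner of \cite{KL}. For $i\ge m$ let
\[
M_i=[u^\beta]\,y^i\,W_{\fo_L}(R^\circ)[[y]]\subset W_{\fo_L}(R)[1/\varpi].
\]
Elements of $M_i$ converge on $\{\rho<1\}$, with valuation at least $\beta+(1-\rho)(i-\beta)$. Expanding $(1-y)^{-j}$ shows that $f'\in M_m$. Since $\beta-i\le0$, the map $\Fr^{-1}$ preserves $M_i$. On $M_i/M_{i+1}=u^{\beta-i}R^\circ$, the map $1-\Fr^{-1}$ is $z\mapsto z-z^{1/q}$. This is surjective, because Artin--Schreier coverings of $S$ split. By successive approximation there is $w'\in M_m$ with $w'-\Fr^{-1}w'=f'$. The function $w=\Fr^{-1}w'$ converges on $\{\rho<q\}$ and satisfies $v(w)\ge\beta$.

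Now $h=w+\sum_{n\ge0}\Fr^nf'$ is $\Fr$-invariant. It descends to $\cX_{S,L}$, with a pole only along $\xi_0=0$. On the fundamental domain $\{1\le\rho<q\}$ we have
\[
v(h-f')\ge\beta,\qquad v(f')\ge\sigma+j\big(\tau+1-v(\xi_0)\big).
\]
In this domain $v(\xi_0)$ is at most $1+\tau$ on $\cX^\circ$, at most $1+b$ on $\gamma\D$ for $\gamma\ne1$, and equal to $1$ on $\Omega$. This gives (a) and (b).

In (c), the terms with $j\ge2$ have $\beta>0$ and do not contribute. For $j=1$ we have $\beta=m=0$ and $f'=-[zu^\tau](1-y)^{-1}$. The leading coefficient $w_0$ of $w$ therefore satisfies $w_0^q-w_0=-zu^\tau$. The rest of $h$ has positive valuation on $\{1<\rho<q\}$, by \eqref{tail} and the estimate for $M_1$.
\end{proof}

\textsc{Gluing $G$-bundles.} For $n\in G(\partial\D)$, let $\cE_n$ be the $G$-bundle on $\cX_S$ obtained by gluing the trivial bundles on $\cX^{\circ\circ}/\Gamma$ and $\D$ by $n$. A section of $\cE_n$ over $\cX_{S,L}$ is an element $h\in G(\cX^{\circ\circ})$ such that $\gamma(n)^{-1}h$ extends to $\gamma\D$ for each $\gamma$. We call $h$ \emph{close} if $h\in G_{s-\delta/4}$ on $\Omega$, and \emph{$X$-close} if moreover $v(\theta(h))>0$ on $\Omega$. On $G_{s-\delta/4}$, the function $\theta$ is additive and $\Gamma$-equivariant modulo elements of positive valuation. So both conditions are defined by $\Gamma$-stable subgroups.

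\begin{prop}\label{cousin}
Let $S$ be strictly totally disconnected and $n\in G_{3\delta/4}(\partial\D)$.
\begin{enumerate}
\item[(a)] $\cE_n$ has a close section.
\item[(b)] If $v(\theta(n))>-\tau$, then $\cE_n$ has an $X$-close section.
\item[(c)] Suppose $n\in G_\delta(\partial\D)$ and $\overline X\ne0$. Let $c$ be the coefficient of $t^{-1}$ in the reduction of $[u^\tau]\theta(n)$. Then there are a close section $h$ and $w\in R^\circ$ with $w^{q_F}-w\equiv-c$ such that $v(\theta(h)-e[w])>0$ on $\{\rho=3/2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose given $n_\gamma\in G_\sigma(\gamma\partial\D)$ for all $\gamma$, with $\sigma>0$. Apply Lemma~\ref{linear} and its $\Gamma$-translates to the coordinates of the $\log n_\gamma$, and add the results. We obtain $H\in\fg_\sigma(\cX^{\circ\circ})$, lying in $\fg_{\sigma+\tau}$ on $\Omega$, and $H_\gamma\in\fg_\sigma(\gamma\D)$, with $\log n_\gamma\equiv H+H_\gamma$ modulo $\fg_{\sigma+\delta}$. Then
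\[
\exp(H)^{-1}\,n_\gamma\,\exp(H_\gamma)^{-1}\in G_{\sigma+\min(\sigma,\delta)}.
\]
Start from $n_\gamma=\gamma(n)$ and iterate. The product of the successive $\exp(H)$ converges to a section $h$. On $\Omega$, the first factor lies in $G_{s-\delta/4}$ and all the others lie in $G_{s+\delta/2}$. This proves (a). It also shows that $v(\theta(h)-\langle X,H\rangle)>0$ on $\Omega$, where $H$ comes from the first step.

In the first step we may take $H=\sum_\gamma\gamma(H')$, where $H'$ is the solution for the single disc $\D$. We may use any linear coordinates on $\fg(L)$ which are orthogonal for the norm defined by $x$. If $X\neq0$, we take $X$ to be one of them. As $X$ is $\Gamma$-invariant, $\langle X,H\rangle=\sum_\gamma\gamma(h')$, where $h'$ is given by Lemma~\ref{linear} for $f=\theta(n)$.

In case (b) we can use a bound $\sigma>-\tau$ for this coordinate, and then $v(h')>0$ on $\Omega$. In case (c), Lemma~\ref{linear}(c) gives $\sum_\gamma\gamma(h')\equiv e[w]$ on $\{\rho=3/2\}$, with $w=\sum_{0\le i<[k_L:k_F]}w_0^{q_F^i}$. Finally $w^{q_F}-w=w_0^q-w_0$.
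\end{proof}

For a compact open subgroup $J\subset G(F)$, a \emph{$J$-structure} on a $G$-bundle is a $J$-torsor of global sections.

\begin{cor}\label{level}
Consider a family of $G$-bundles over a connected locally spatial diamond over $C$, trivialized on $\cX^{\circ\circ}/\Gamma$. Suppose that it is $v$-locally of the form $\cE_n$ with $n$ as in {\rm(a)} (resp.\ {\rm(b)}), and that $n=1$ at some geometric point. Then the $\Gamma$-invariant close (resp.\ $X$-close) sections form a $J_s$-structure (resp.\ a $J_X$-structure).
\end{cor}

\begin{proof}
The automorphism sheaf of the trivial bundle on $\cX_{S,L}$ is $\underline{G(L)}$ \cite[III.2]{FS}. By Proposition~\ref{cousin}, the close (resp.\ $X$-close) sections form a torsor $\sT$ under $K=G(L)_{x,s}$ (resp.\ under its subgroup $K=\{v(\theta)>0\}$). The group $\Gamma$ acts compatibly on $\sT$ and $K$.

Let $K'\subset K$ be open, normal and $\Gamma$-stable. Then $(\sT/K')^\Gamma$ is finite \'etale over the base. It is nonempty where $n=1$, so it is surjective. Hence $\sT^\Gamma=\varprojlim(\sT/K')^\Gamma$ covers the base, and is a $K^\Gamma$-torsor.
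\end{proof}

\section{Depth-comparison: the upper bound}\label{sec:upper}

\textsc{Hecke operators.} Let $\fo$ be the ring of integers of a finite extension of $\Q_\ell$ containing $\sqrt{q_F}$ and the $p$-th roots of unity. Let $\Lambda=\fo/\ell^N$. We use the following facts from \cite[VIII.4, IX.2, IX.4, IX.5, IX.7]{FS}.

Let $V$ be a representation of $G^\vee\rtimes\Gamma$ on a finite free $\fo$-module. It defines a Hecke operator $T_V$ on $D(\Bun_G,\Lambda)$, whose kernel is the Satake sheaf of $V$. This operator preserves colimits and compact objects, and $W_F$ acts on it through the motion of the leg. On $T_V(B)$, for $B$ compact, wild inertia acts through a finite quotient. For $\gamma\in W_F$, the excursion operator $z_{V,\gamma}$ is the composite
\[
\mathrm{id}\longrightarrow T_{V^\vee}T_V\xrightarrow{\ \gamma\text{ on }T_V\ }T_{V^\vee}T_V\longrightarrow\mathrm{id}.
\]
Smooth representations of $G(F)$ are sheaves on the open stratum of trivial bundles, extended by zero. On them, $z_{V,\gamma}$ is the reduction of an element of the Bernstein centre over $\fo$. That element acts on $\pi\in\Pi(G,F)$ by the trace of $\lambda_G(\pi)(\gamma)$ on $V$.

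Call $\mu\in X_*(\bT)$ \emph{small} if it is minuscule (possibly central) or is the coroot of a long root of a simple factor. The small cocharacters generate $X_*(\bT)$. Let $\Gr_\mu\subset\Gr_{\le\mu}$ be the Schubert cell and variety over $\Spd\breve L$, of dimension $d$. The complement of $\Gr_\mu$ is empty or is the origin.

Inducing a Weyl module from $G^\vee$ to $G^\vee\rtimes\Gamma$ gives a representation $V(\mu)$ whose Satake sheaf over $\Spd\breve L$ is $\bigoplus_{\gamma\in\Gamma}\cS_{\gamma\mu}$. Here $\cS_\mu$ is supported on $\Gr_{\le\mu}$ and equals $\Lambda[d]$ on $\Gr_\mu$. The $V(\mu)$, for $\mu$ small, are jointly faithful on $G^\vee$.

\smallskip
\textsc{Galleries.} We use the resolution of $\Gr_{\le\mu}$ by galleries \cite{NP,GaL}; compare \cite[VI.5]{FS}. In the standard apartment, consider the segment from the origin to its translate by $\mu(t)$. The facets which it meets give parahoric group schemes over $\Z_p[t]$ \cite[\S4]{PZ}
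\[
\bG=\bP_0\supset\bQ_1\subset\bP_1\supset\cdots\subset\bP_m=\mu(t)\bG\mu(t)^{-1}.
\]
Here $m=1$ if $\mu$ is minuscule. Otherwise $m=2$, and $\bP_1$ belongs to the midpoint. For a sheaf of rings $\cA$ with a non-zero-divisor $t$, form the sheaves
\[
H(\cA)=\bP_0(\cA)\times^{\bQ_1(\cA)}\cdots\times^{\bQ_m(\cA)}\bP_m(\cA),\quad
D(\cA)=H(\cA)/\bG(\cA),\quad D'(\cA)=\bG(\cA)\backslash H(\cA).
\]
The right action is through $\bG\simeq\bP_m$. For $\bp=(p_i)\in H(\cA)$ put $|\bp|=p_0\cdots p_m\mu(t)\in\bG(\cA[1/t])$. This map is equivariant on both sides.

We take for $(\cA,t)$ one of $(B^+_{\mathrm{dR}},t_a)$, $(A^+,t_a)$ and $(\overline A,t)$, where $\overline A=A^+/[u^\delta]$. By \eqref{rings}, $\cA/t$ is then $\cO^\sharp$, $\cO^{\sharp+}$ or $\cO^+/u^\delta$. Each $\bQ_i$ is the inverse image of a parabolic subgroup of the reductive quotient at $t=0$ of either neighbour. Since root elements lift, $D(\cA)$ and $D'(\cA)$ are towers of fibrations with fibres $Z(\cA/t)$, where $Z$ is a flag variety. This has three consequences.

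\begin{itemize}
\item $D=D(B^+_{\mathrm{dR}})$ and $D'=D'(B^+_{\mathrm{dR}})$ depend only on the leg. They are proper and cohomologically smooth of dimension $d$ over $\Spd\breve L$. They classify galleries of modifications which start, respectively end, at a given bundle. The map $D\to\Gr_{\le\mu}$ is an isomorphism over $\Gr_\mu$. If $m=2$, its fibre over the origin is a flag variety.
\item Since $Z(\cO^{\sharp+})=Z(\cO^\sharp)$, we have $D(A^+,t_a)=D$ and $D'(A^+,t_a)=D'$ over $U$.
\item The fibres of $D'(A^+,t_a)\to D'(\overline A)$ are open in $D'$. They are towers of $v$-locally trivial closed polydisc bundles.
\end{itemize}

Put $g_x=x([u])^{-1}\in\bT(A)$. Conjugation by $g_x$ carries the congruence subgroup of $\bG$ of level $[u^\sigma]$ to $G_\sigma$. Since $\varpi/[u]\equiv1$ in $A^+$, the form $[u^s]\Ad^*(g_x)^{-1}X$ lies in $\fg^*(A^+)$ and reduces to $\overline X$.

\begin{lem}\label{frame}
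Suppose that $\overline X$ is nilpotent. There is $g_1\in G(A)$, defined over $C$, with $J_s\subset g_1\bG(A^+)g_1^{-1}$ and with the following property. If $n'\in\bG(\cO^+(\partial\D))$ and $n'\equiv1\bmod[u^\delta]$, then $n=g_1n'g_1^{-1}$ lies in $G_{3\delta/4}$ and $v(\theta(n))>-\tau$.
\end{lem}

\begin{proof}
By the Hilbert--Mumford criterion, there are $g_0\in\bG(\fo_{\breve L})$ and $\nu\in X_*(\bT)$ such that $\Ad^*(g_0)^{-1}\overline X$ has only positive $\nu$-weights. Put $g_1=g_xg_0\nu([u^{-\epsilon}])$, with $\epsilon>0$ rational and small. Then $[u^s]\Ad^*(g_1)^{-1}X$ has positive valuation. Indeed, the components of positive weight gain at least $\epsilon$, while the others had positive valuation and lose only $O(\epsilon)$.

Conjugation by $g_0\nu([u^{-\epsilon}])$ shifts congruence levels by $O(\epsilon)$. For small $\epsilon$ this gives the assertion on $J_s$, and $n\in G_{3\delta/4}$. It also gives $\log n\equiv\Ad(g_1)\log n'$ modulo $\fg_{3\delta/2}$. Hence $v(\theta(n))>\delta-s=-\tau$.
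\end{proof}

\begin{prop}\label{transport}
Suppose that $\overline X$ is nilpotent. Let $\cE$ be the bundle attached to a $G$-isocrystal over $k$. Let $\sM\to\Spd\breve L$ classify galleries ending at $\cE$, together with a $J_X$-structure on the initial bundle. Then $W_L^s$ acts trivially on the compactly supported cohomology of the geometric fibre of $\sM$, with coefficients in $\Lambda$.
\end{prop}

\begin{proof}
The space $\sM$ is separated and \'etale over $D'$ \cite[III.2]{FS}, so it is cohomologically smooth. Let $\sM_U$ be its pull-back to $U$, and $\sM_0$ the fibre at $a=0$.

Let $\sN$ be the sheaf over $U$ of pairs
\begin{equation}\label{pairs}
(\bp,\bp')\in H(A^+,t)\times H(A^+,t_a),\qquad\bp\equiv\bp'\bmod[u^\delta].
\end{equation}
These are taken modulo simultaneous right translation by $\bG(A^+)$, and modulo left translation of $\bp'$ by the kernel of the surjection $\bG(A^+)\to\bG(\overline A)$. The congruence makes sense because $t_a\equiv t$. The fibres of $\sN\to D_0\times U$ are fibres of $D'(A^+,t_a)\to D'(\overline A)$. So this map is a tower of closed polydisc bundles, and $\sN$ is connected.

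Frame the trivial bundle on $\D$ by $g_1$. A point of $\sN$ then gives a gallery with leg $\xi_0$ from the trivial bundle to a bundle $\cE'$. It also gives a gallery with leg $\xi_a$ from $\cE_n$ to the same $\cE'$, where
\[
n=g_1\,|\bp|\,|\bp'|^{-1}g_1^{-1}.
\]
On $\partial\D$ we have $|\bp||\bp'|^{-1}\equiv1\bmod[u^\delta]$. Moreover $n=1$ when $a=0$ and $\bp'=\bp$. By Lemma~\ref{frame} and Corollary~\ref{level}, the bundle $\cE_n$ has a canonical $J_X$-structure. The group $J_X$ acts on $\sN$ by left translation of both entries, through conjugation by $g_1^{-1}$. The $J_X$-structure is equivariant, since left multiplication by $J_X$ preserves $X$-closeness.

Let $\sR$ be the fibre over $\cE$ of the map $[\sN/J_X]\to\Bun_G$ given by $\cE'$. The two galleries define maps over $U$
\[
\sM_0\times U\xleftarrow{\ \mathrm{pr}_1\ }\sR\xrightarrow{\ \mathrm{pr}_2\ }\sM_U.
\]
The map $\mathrm{pr}_1$ is a tower of closed polydisc bundles. Over $a=0$, the locus $\bp'=\bp$ is a common section of $\mathrm{pr}_1$ and $\mathrm{pr}_2$.

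For a cohomologically smooth map $f$ to $U$, the relative homology $Rf_!Rf^!\Lambda$ is covariant in the source and commutes with base change \cite[\S23]{Sch}. On it, $\mathrm{pr}_1$ induces an isomorphism. So $\mathrm{pr}_{2*}\mathrm{pr}_{1*}^{-1}$ maps constant sheaves to the homology sheaves of $\sM_U$. By the common section, it is the identity on the stalks at $0$. Thus every element of these stalks extends to a section over $U$.

Up to a shift, these homology sheaves are the pull-backs of the smooth inertia modules $H^i_c(\sM_0,\Lambda)$. As $U$ is connected and quasicompact, each finite submodule pulls back to a constant sheaf. Now apply Lemma~\ref{ram}.
\end{proof}

\begin{thm}\label{upper}
Let $G$ be any connected reductive $F$-group and let $s>b$. Suppose that $\overline X$ is nilpotent, for instance $X=0$. If $\pi\in\Pi(G,F)$ has a nonzero $J_X$-fixed vector, then the cocycle of $\lambda_G(\pi)$ is trivial on $W_L^s$.
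\end{thm}

\begin{proof}
Put $P=W_L^s$. As $P$ is pro-$p$, the smooth $\Lambda[P]$-modules with trivial action are closed under subquotients and extensions. Let $B=\text{c-Ind}_{J_X}^{G(F)}\Lambda$, a compact object, and let $V=V(\mu)$.

The stalk of $T_V(B)$ at $\cE$ is a sum over the conjugates of $\mu$. The term for $\mu$ is the compactly supported cohomology, with coefficients in $\cS_\mu$, of the fibre of $[\Gr_{\le\mu}/J_X]\to\Bun_G$. If $m=1$, this fibre is $\sM$, and $P$ acts trivially by Proposition~\ref{transport}.

Suppose $m=2$. The part of $\sM$ over the origin is empty, or is the product of $G(F)/J_X$ with a flag variety. So $P$ acts trivially on its cohomology. By excision, $P$ acts trivially on the cohomology of the part over $\Gr_\mu$. It also acts trivially on the stalk of $\cS_\mu$ at the origin, since it does so on $H^*(\Gr_{\le\mu},\cS_\mu)$ and on $H_c^*(\Gr_\mu)$.

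In both cases $P$ acts trivially on the cohomology of every stalk of $T_V(B)$. It acts on $T_V(B)$ through a finite $p$-group, and the direct summand complementary to the invariants has zero stalks. So the action is trivial, and $z_{V,\gamma}=\operatorname{rank}V$ on $B$ for all $\gamma\in P$.

This holds for every $N$, hence over $\fo$, hence on $\pi$. The element $\lambda_G(\pi)(\gamma)$ of $G^\vee\rtimes\Gamma$ has finite order, so it acts trivially on $V$. The $V(\mu)$ are jointly faithful, and the theorem follows.
\end{proof}

\section{Depth-comparison: the case of equality}\label{sec:equal}

In this section $G$ is tame and $\overline X$ is not nilpotent. For $\mu\in X_*(\bT)$, let $\fn_\mu$ be the span of the $\se_\alpha$ with $\langle\alpha,\mu\rangle<0$. Let $\bP_\mu\subset\bG$ be the parabolic subgroup with this nilradical, and let $d\mu\in\ft$ be the derivative of $\mu$. Write $h_\alpha=d\alpha^\vee$.

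\begin{lem}\label{borel}
Every element of $\fg^*(k)$ has a conjugate which vanishes on $\fn$. There are a small $\mu$ and a conjugate $X'$ of $\overline X$ such that $X'|_{\fn_\mu}=0$ and $c:=\langle X',d\mu\rangle\neq0$.
\end{lem}

\begin{proof}
A linear form on $\fg$ defines a section of $\bG\times^\bB\fn^*$. The top Chern number of this bundle is, up to sign, the order of the Weyl group. So the section has a zero, which proves the first assertion.

Let $X'$ be a conjugate of $\overline X$ vanishing on $\fn$. Then $X'|_\ft\ne0$, since $\overline X$ is not nilpotent. The set of restrictions $X'|_\ft$ obtained in this way is stable under each simple reflection $s_\alpha$. Indeed, if $\langle X',h_\alpha\rangle=0$, then $s_\alpha$ fixes $X'|_\ft$. Otherwise, conjugation by some $u_\alpha(z)$ makes $X'$ vanish on $\se_{-\alpha}$ without changing $X'|_\fb$, and then $s_\alpha X'$ vanishes on $\fn$.

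Some small $\mu$ has $\langle X',d\mu\rangle\ne0$. By the above we may take $\mu$ antidominant, so that $\fn_\mu\subset\fn$.
\end{proof}

We fix such $\mu$ and $c$.

\smallskip
\textsc{A computation over the residue field.} Let $\Gr_{\mu,k}$ be the orbit of $\mu(t)$ under $\bG(k[[t]])$ in the affine Grassmannian over $k$. For $z=g\mu(t)$, let $N_z$ be the image of $\Ad(z)\fg[[t]]$ in $\fg(\!(t)\!)/\fg[[t]]$. These spaces form a vector bundle $N_0$ of rank $d$. Define
\[
\mathsf N=\{(z,a,Y): a\in\A^1,\ Y\in N_z-a\,t^{-1}\Ad(g)d\mu\},\qquad f(z,a,Y)=\langle\overline X,\res Y\rangle,
\]
where $\res$ is the coefficient of $t^{-1}$. The coset does not depend on $g$, because $t^{-1}\Ad(g)d\mu\equiv(dz/dt)z^{-1}$. So $\mathsf N$ is an $N_0$-torsor over $\Gr_{\mu,k}\times\A^1$. Let $\mathsf p\colon\mathsf N\to\A^1$ be the projection. Let $\sL(\cdot)$ denote the Artin--Schreier sheaf attached to a nontrivial character of $k_F$.

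\begin{lem}\label{fourier}
There is a class $\kappa\in H^{2d}(\A^1,R\mathsf p_!\sL(f+ca))$ whose restriction to the zero section over $a=0$ is $m_0$ times a generator of $H^{2d}_c(\Gr_{\mu,k},\Lambda)$. Here $m_0$ is a positive integer independent of $\Lambda$.
\end{lem}

\begin{proof}
Each $X'\in\fg^*$ defines the section $Y\mapsto\langle X',\res Y\rangle$ of $N_0^*$. Let $\sZ\subset\Gr_{\mu,k}\times\fg^*$ be the universal zero scheme. On it, $l(z,X')=\langle X',\Ad(g(0))d\mu\rangle$ is a well-defined function. The part of $\sZ$ over $\bG\cdot\mu(t)=\bG/\bP_\mu$ is $\sZ'=\bG\times^{\bP_\mu}\fn_\mu^\perp$.

We claim that $l$ vanishes at all points of $\sZ\smallsetminus\sZ'$. There are no such points if $\mu$ is minuscule. If $\mu=\alpha^\vee$, such a point is $\bG$-conjugate to one with $z=u_\alpha(yt)\mu(t)$ and $y\ne0$. Then $N_z$ contains $\Ad(u_\alpha(yt))t^{-2}\se_{-\alpha}$, whose residue is $\pm y\,d\mu$. This proves the claim.

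The variety $\sZ'$ is irreducible of dimension $\dim\fg$. It is proper over $\fg^*$, and surjective by Lemma~\ref{borel}. Let $Z$ be the fibre of $\sZ$ over $\overline X$. By the claim, $l$ takes finitely many values on $Z$, and $Z_c=Z\cap\{l=c\}$ is proper, nonempty, and open and closed in $Z$.

By Stein factorization of $\sZ'\to\fg^*$, over a connected \'etale neighbourhood of $\overline X$ the scheme $Z_c$ extends to an open and closed part of $\sZ$ which is proper over the base and on which $l\ne0$. This part has pure codimension $d$, and its components dominate the base. Let $m_0>0$ be its generic degree. By conservation of number \cite[\S\S10.2, 14.1]{Ful}, the localized top Chern class of the section $\overline X$ of $N_0^*$ has degree $m_0$ on $Z_c$.

Now take the direct image with compact supports of $\sL(f+ca)$ on $\Gr_{\mu,k}\times\A^1$. It vanishes outside $Z\times\A^1$, where $f$ is a nonconstant affine function on the fibres. On $Z\times\A^1$ it is $\sL((c-l)a)[-2d]$. So it has $\Lambda_{Z_c\times\A^1}[-2d]$ as a direct summand. As $Z_c$ is proper, the unit section of this summand defines a class $\kappa$.

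Restriction to the zero section is a map $\Lambda_Z[-2d]\to\Lambda$, that is, a class in $H_Z^{2d}(\Gr_{\mu,k})$. It is the pull-back, by the section $\overline X$, of the analogous class on the total space of $N_0^*$, with support in the zero section. The latter is a unit times the Thom class. To check this, take one fibre $N_z$. The restriction
\[
H_c^{2d}\big(N_z^*\times N_z,\sL(\langle\,,\rangle)\big)\longrightarrow H^{2d}_c(N_z^*\times0,\Lambda)
\]
is an isomorphism, as one sees by integrating first along $N_z^*$. So our class is a unit times the localized top Chern class, and the lemma follows.
\end{proof}

\textsc{Lifting to the curve.} Repeat the construction \eqref{pairs} with $t$ and $t_a$ exchanged, and with the frame $g_x$. Let $D^\circ\subset D_U$ be the $\bG(A^+)$-orbit of the gallery $(1,\dots,1)$. It is a quasicompact open subspace of $\Gr_\mu$ over $U$. It is a flag variety if $m=1$, and a closed disc bundle over one if $m=2$. Let $\sN^\circ$ be the space of pairs whose first member lies over $D^\circ$. Its points are represented by
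\[
|\bp|=g\mu(t_a),\qquad n':=|\bp||\bp'|^{-1}=g\,\mu(t_a)\,n_0\,\mu(t)^{-1}g^{-1},
\]
with $g,n_0\in\bG(A^+)$ and $n_0\equiv1\bmod[u^\delta]$. We obtain charts, indexed by the Weyl group, by taking
\begin{equation}\label{charts}
g=w\prod_{\langle\alpha,\mu\rangle>0}u_\alpha(y_\alpha),\qquad n_0=\prod_{\langle\alpha,\mu\rangle<0}u_\alpha([u^\delta]y_\alpha),\qquad y_\alpha\in A^+.
\end{equation}
The space $\sN^\circ$ is connected and quasicompact. It is open in the space of chains made of a modification of the trivial bundle of type $\mu$ at $\xi_a$, followed by one of type $-\mu$ at $\xi_0$. The last bundle of the chain is $\cE_n$, with $n=g_xn'g_x^{-1}$. Corollary~\ref{level} gives it a $J_s$-structure. For any $J_s$-torsor, write $\sL_X$ for the rank one local system defined by $\chi_X$.

Let $Y$ be the polar part of the reduction of $[u^{-\delta}]\log n'$ modulo $R^{\circ\circ}$. Since $t_a/t=1-[u^\delta a]/t$, the triple $(\bar g\mu(t),\bar a,Y)$ is a point of $\mathsf N(R^+/R^{\circ\circ})$. It does not depend on the representative $(\bp,\bp')$.

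For $S$ strictly totally disconnected, \'etale sheaves on $S$ and on $\Spec(R^+/R^{\circ\circ})$ are both just sheaves on $|S|$. By descent we get a pull-back functor $\spe^*$ from \'etale complexes on $\mathsf N$ to those on $\sN^\circ$; compare the specialization maps of \cite{Gle}.

The coefficient of $t^{-1}$ in the reduction of $[u^\tau]\theta(n)$ is $\langle\overline X,\res Y\rangle$. By Proposition~\ref{cousin}(c), the map $h\mapsto\theta(h)$ identifies the push-out of the $J_s$-structure along $\theta\colon J_s\to k_L$ with the torsor $ew+k_L$, where $w^{q_F}-w=-f$. The character $\psi$ extends to $k_L$, and $p\nmid e$. So for a suitable nontrivial character of $k_F$,
\begin{equation}\label{AS}
\sL_X\simeq\spe^*\sL(f)\quad\text{on }\sN^\circ.
\end{equation}

\begin{lem}\label{lift}
Let $\mathsf p^\circ\colon\sN^\circ\to U$ be the projection. There is a morphism from a nontrivial Artin--Schreier sheaf on $U$ to $R^{2d}\mathsf p^\circ_!\sL_X$ with the following property. The image $\kappa_0$ of a generator of the stalk at $0$ restricts, on the locus $D_0^\circ=\{a=0,\ \bp'=\bp\}$, to $m_0$ times a generator of $H_c^{2d}(D^\circ_0,\Lambda)$.
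\end{lem}

\begin{proof}
Choose a compactification $\overline{\mathsf N}$ of $\mathsf N$ over $\A^1$. Let $\overline{\sN^\circ}$ be the canonical compactification of $\sN^\circ$ over $U$ \cite[\S18]{Sch}. Its $(R,R^+)$-points are the $(R,R^\circ)$-points of $\sN^\circ$ with $a\in R^+$.

For $S$ strictly totally disconnected, the local rings of $R^+/R^{\circ\circ}$ are valuation rings. By the valuative criterion, the map $\Spec(R^\circ/R^{\circ\circ})\to\mathsf N$ extends uniquely to $\Spec(R^+/R^{\circ\circ})\to\overline{\mathsf N}$. The inverse image of $\mathsf N$ is $\sN^\circ$. Indeed, the charts \eqref{charts} reduce to charts of $\mathsf N$, and an element of $R^\circ$ lies in $R^+$ if and only if its reduction lies in $R^+/R^{\circ\circ}$.

So $\spe^*$ commutes with extension by zero, and acts on cohomology with compact supports relative to the base. By \eqref{AS}, the class $\spe^*\kappa$ gives a morphism from the pull-back of $\sL(-ca)$ to $R^{2d}\mathsf p_!^\circ\sL_X$. This pull-back is nontrivial because $c\ne0$, by the argument with exponents in Lemma~\ref{ram}.

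By Lemma~\ref{fourier}, it remains to see that $\spe^*\colon H^{2d}_c(\Gr_{\mu,k})\to H_c^{2d}(D_0^\circ)$ is an isomorphism. For a flag variety, $\spe^*$ is an isomorphism by good reduction \cite[\S3.5]{Hub}. The case of $\mathbb P^1$ shows that it identifies $H^*_c$ of $\A^1$ with $H_c^*$ of the closed disc. If $m=2$, apply this to the fibres over the flag variety.
\end{proof}

\textsc{Return to the Bernstein centre.} Let $V=V(\mu)$ have rank $n$, and put $P=W_L^s$. On compact objects we can define
\[
\eta=1-\int_P\gamma\,d\gamma\in\mathrm{End}(T_V),\qquad
\zeta=n-\int_Pz_{V,\gamma}\,d\gamma,\qquad
\varepsilon=\prod_{i=1}^n(\zeta-i),
\]
where $P$ has volume $1$. The next lemma is a variant of the Cayley--Hamilton argument of \cite[\S7]{Laf}.

\begin{lem}\label{CH}
For every compact $B$, the central element $\varepsilon$ annihilates the direct summand $\eta T_V(B)$.
\end{lem}

\begin{proof}
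By fusion, $T_V^{\,j}=T_{V^{\otimes j}}$ carries compatible actions of $W_F^{j}$ (the $j$-fold product) and of the symmetric group. Let $\mathsf a_j$ be the product of $\eta^{\otimes j}$ with $\sum_\sigma\mathrm{sgn}(\sigma)\sigma$. Take the partial trace of $\mathsf a_{j+1}$ over the last factor, using the creation and annihilation maps. The permutations fixing that factor contribute $\zeta\mathsf a_j$, since $\zeta$ is the trace of $\eta$. The others contribute $-j\mathsf a_j$, since $\eta^2=\eta$. So the $n$-fold partial trace of $\mathsf a_{n+1}$ is $\varepsilon\eta$. But $\mathsf a_{n+1}=0$, because $V$ has rank $n$.
\end{proof}

\begin{thm}\label{lower}
Let $G$ be tame and suppose that $\overline X$ is not nilpotent. If $\pi$ contains the character $\chi_X$ of $J_s$, then the cocycle of $\lambda_G(\pi)$ is nontrivial on $W_L^s$.
\end{thm}

\begin{proof}
Let $B$ be the direct image with compact supports of $\sL_X$ under $[\Gr_{\mu,0}/J_s]\to\Bun_G\times\Spa C$, the leg being $\xi_0$. By \cite[V.2.3]{FS} we may regard $B$ as an object of $D(\Bun_G,\Lambda)$. Let $\mathsf M$ be the cohomology in degree $d$ of the stalk of $T_V(B)$ at the trivial bundle. It has commuting smooth actions of $G(F)$ and of the inertia group of $L$. Since $B$ is a filtered colimit of compact objects \cite[V.4]{FS}, Lemma~\ref{CH} gives $\varepsilon\eta\mathsf M=0$. Here $\varepsilon$ acts through the Bernstein centre of $G(F)$.

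Let $\sM'\to U$ classify the following data: a modification of the trivial bundle at $\xi_a$ bounded by $\mu$; a further modification of type $-\mu$ at $\xi_0$; and a $J_s$-structure on the resulting bundle. By base change, the pull-back of $\mathsf M$ to $U$ has as a direct summand the $d$-th direct image with compact supports of $\cS_\mu\otimes\sL_X$ from $\sM'$.

Forgetting the $J_s$-structure is an \'etale map, and Corollary~\ref{level} gave a section of it over $\sN^\circ$. So $\sN^\circ$ is open in $\sM'$, and $\cS_\mu=\Lambda[d]$ on it. Extending by zero, we view $\kappa_0$ in $\mathsf M$. The summand $\mathsf M^P$ is constant on $U$ by Lemma~\ref{ram}. It receives no nonzero map from a nontrivial Artin--Schreier sheaf. Hence $\kappa_0=\eta\kappa_0$, and $\varepsilon\kappa_0=0$.

In the fibre $\sM'_0$, the locus where the second modification undoes the first is closed. It is the disjoint union of copies $\Delta_g$ of $\Gr_{\mu,0}$, indexed by the level structures $g\in G(F)/J_s$. Let $I$ be the linear form on $\mathsf M$ given by projection to the above summand, restriction to $\Delta_1$, and the trace map. Then
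\[
\mathsf M\longrightarrow C^\infty(G(F),\Lambda),\qquad y\longmapsto\big(g\mapsto I(gy)\big)
\]
is $G(F)$-equivariant.

The invariant close sections of the trivial bundle are the elements of $J_s$. So $\sN^\circ$ meets only $\Delta_1$, and meets it in $D^\circ_0$. By Lemma~\ref{lift}, the image of $\kappa_0$ is therefore a unit times $m_0\phi$, where $\phi$ equals $\chi_X^{\pm1}$ on $J_s$ and $0$ elsewhere. The sign depends on the convention for $\sL_X$. The argument applies equally to $\sL_X^{-1}$, so we may take the sign to be $+$.

Thus $m_0\varepsilon\phi\equiv0\bmod\ell^N$ for all $N$, and $\varepsilon\phi=0$ over $\fo$. The function $\phi$ generates $\text{c-Ind}_{J_s}^{G(F)}\chi_X$, of which $\pi$ is a quotient. So $\zeta$ acts on $\pi$ by one of $1,\dots,n$. This scalar is the codimension of the invariants of $\lambda_G(\pi)(P)$ in $V\otimes\overline\Q_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
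Here $b=0$ and $W_L^s=W_F^{s/e}$. For (i), choose $x$ at which the depth of $\pi$ is attained, and apply Theorem~\ref{upper} with $X=0$ to every rational $s>e\cdot\dep(\pi)$.

For (ii), take $s=er$. The cocycle is trivial on $W_F^r$ if and only if $\dep(\lambda_G(\pi))<r$. If $\overline X$ is nilpotent, it is trivial there by Theorem~\ref{upper}, since $J_X\subset\ker\chi_X$. Otherwise it is nontrivial there by Theorem~\ref{lower}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Depth-preserving groups}
Let $G$ be tame, and keep the notation $s=er$.

\begin{lem}\label{drop}
Let $\pi$ contain the type $(x,X)$ of depth $r$. Suppose that $X\in\fg^*(L')_{x',\sigma}$ for a finite unramified extension $L'/L$, a point $x'\in\sB(G,L')$ and some $\sigma>-s$. Then $\dep(\pi)<r$.
\end{lem}

\begin{proof}
The set of such $x'$ is closed, convex and $\Gal(L'/F)$-stable. So it contains a fixed point, which lies in $\sB(G,F)$. Let $x''$ be obtained by moving $x$ slightly towards that point. Then $X\in\fg^*(F)_{x'',(-r)+}$ and $G(F)_{x,r+}\subset G(F)_{x'',r}\subset G(F)_{x,r}$. Hence $\chi_X$ is trivial on $G(F)_{x'',r}$.
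\end{proof}

The torsion primes of $G^\vee$ are the following \cite{St}:
\begin{itemize}
\item those for which the quotient of $X^*(\bT)$ by the root lattice has $p$-torsion;
\item $2$, if $\bG$ has a factor of type $\mathrm C_n$ ($n\ge3$), $\mathrm D_n$ ($n\ge4$), or of exceptional type;
\item $3$, if it has a factor $\mathrm F_4$ or $\mathrm E_n$; and $5$, if it has a factor $\mathrm E_8$.
\end{itemize}

We use Kostant's slice \cite{Ko}, in the coadjoint representation. Let $\omega\in\fg^*$ take the value $1$ on the simple root vectors and $0$ on the other $\se_i$. The group $\bN$ acts on $\omega+\fn^\perp$. Let $\rho^\vee$ be the half-sum of the positive coroots. The action of $z\in\mathbb G_m$ by $z\Ad^*(\rho^\vee(z))$ contracts $\omega+\fn^\perp$ to $\omega$. Let $\bB^-$ be the Borel subgroup containing $\bT$ and opposite to $\bB$.

\begin{lem}\label{kostant}
\begin{enumerate}
\item[(a)] Over an algebraically closed field, let $Y\in\omega+\fn^\perp$ vanish on the nilradical of the Lie algebra of a Borel subgroup $\bB'$. Then $\bB'$ is $\bN$-conjugate to $\bB^-$.
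\item[(b)] The map $g\mapsto g\omega$ is a bijection from $\bN(k)$ to the set of nilpotent elements of $\omega+\fn^\perp(k)$. The only Borel subgroup on whose Lie algebra $g\omega$ vanishes is $g\bB^-g^{-1}$.
\item[(c)] Its differential $\fn_k\to\fn_k^\perp$ is injective if and only if $p$ is not a torsion prime of $G^\vee$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Otherwise, by the Bruhat decomposition, the nilradical contains $\Ad(g)\se_\alpha$ for some $g\in\bN$ and some simple root $\alpha$. On this vector $Y$ takes the value $1$.

(b) A nilpotent form vanishes on a Borel subalgebra, by the Hilbert--Mumford criterion. So surjectivity follows from (a). The Borel subgroups whose Lie algebra is killed by $\omega$ form a projective subvariety of the big cell, stable under $\rho^\vee$. It is therefore the single point $\bB^-$. This gives the remaining assertions.

(c) The map is graded by height. In height $1$ it is injective if and only if the simple roots are linearly independent in $X^*(\bT)\otimes k$. This accounts for the first kind of torsion prime.

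In height $j\ge2$ we may assume the root system irreducible. The matrix entries are the structure constants $N_{\gamma,-\beta}$, where $\gamma$ has height $j$ and $\gamma-\beta$ is simple. Suppose that $p$ is not the ratio of the squared root lengths. Up to units, an invariant form identifies this matrix with the transpose of that of $\ad(\sum_{\alpha\text{ simple}}\se_\alpha)$ from height $j-1$ to height $j$. The latter is surjective for all $j\ge2$ exactly when $p$ is good \cite[\S2]{Spr}. This agrees with the list. Three cases remain.

For $\mathrm G_2$ and $p=3$, there is one root in each height $j\ge2$, and it has an entry $\pm1$ or $\pm2$. The map is injective.

For $\mathrm B_n$ and $p=2$, arrange the positive roots in the chains
\[
\epsilon_i-\epsilon_{i+1},\ \dots,\ \epsilon_i-\epsilon_n,\ \epsilon_i,\ \epsilon_i+\epsilon_n,\ \dots,\ \epsilon_i+\epsilon_{i+1}.
\]
Pair each $\gamma$ with its predecessor $\beta$. As $\gamma+\beta$ is not a root, this gives a triangular maximal minor with diagonal entries $\pm1$. The map is injective.

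For $\mathrm C_3$, the matrix from $\{\epsilon_1+\epsilon_3,2\epsilon_2\}$ to $\{\epsilon_1-\epsilon_3,\epsilon_2+\epsilon_3\}$ has determinant $\pm2$. Its kernel for $p=2$ persists in $\mathrm C_n$ ($n\geq3$) and $\mathrm F_4$, which have a standard Levi subgroup of type $\mathrm C_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
For (i) and (ii), by Theorem~\ref{main}, it suffices to show that the hypothesis of Lemma~\ref{drop} holds whenever $\overline X$ is nilpotent. Let $\bH\subset\bG_k$ be generated by $\bT$ and the root groups with $\alpha(x)\in\Z$. It is the reductive quotient of $G_{L^\ur}$ at $x$.

(i) This step is also in \cite{CDT}. Choose $L$ so that $s\in\Z$. Then $\overline X$ is a linear form on the Lie algebra of $\bH$. Apply the first assertion of Lemma~\ref{borel} to $\bH$. It shows that a cocharacter of $\bT$ contracts some $\bH$-conjugate of $\overline X$ to an element of $\ft^*$. That element is nilpotent. Its $\bG$-orbit is closed, since $\bT$ fixes it. So it is $0$. Lift the conjugating element to $G(L')_{x,0}$, and move $x$ slightly in the direction of the cocharacter. This gives $x'$.

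(ii) The hypothesis of Lemma~\ref{drop}, read as a condition on an element of $\fg^*(L)$, is unaffected if $\bG$ is replaced by a central extension by a split torus. It is also unaffected if $X$ is changed by an element of $\fg^*(L)_{x,(-s)+}$: move $x'$ towards $x$. So we may assume that the derived group is simply connected, whence all $h_\alpha\ne0$. By Zariski density we may also assume that $X$ is geometrically conjugate to some $X_0\in\ft^*$ with $\langle X_0,h_\alpha\rangle\neq0$ for all $\alpha$.

By Lemma~\ref{kostant}(c), $\ad^*(\fn)\omega$ has a graded complement $\mathfrak v$ in $\fn^\perp$ over $\Z_p$. Put $\Sigma=\omega+\mathfrak v$. The map $\bN\times\Sigma\to\omega+\fn^\perp$ is an isomorphism, and $\bG\times\Sigma\to\fg^*$ is smooth. By the contracting action it is enough to check both on tangent spaces at $(1,\omega)$. For the second map, note that $\ad^*(\fg)\omega\to\fn^*$ is onto, by the transpose of (c).

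The form $X_0$ is conjugate to $\omega+X_0$ under the unipotent radical of $\bB^-$. By Lemma~\ref{kostant}(a), every conjugate of $X_0$ in $\omega+\fn^\perp$ is $\bN$-conjugate to $\omega+X_0$. So the orbit of $X$ meets $\Sigma$ in exactly one geometric point $Y$.

As $\bN$ acts freely, (a) also shows that a Borel subgroup whose nilradical is killed by $Y$ is determined by the form that $Y$ induces on its Cartan quotient. Hence the stabilizer of $X_0$ normalizes each Borel subgroup containing $\bT$. Its Lie algebra is $\ft$, so it equals $\bT$. The smooth fibre of $\bG\times\Sigma\to\fg^*$ over $X$ is thus a torsor under a torus. It has a point over $L^\ur$, a field of dimension at most one. So $X$ is conjugate to $Y\in\Sigma(L')$ over a finite unramified extension $L'$.

Write $Y=\omega+\sum y_i\mathsf v_i$, where $(\mathsf v_i)$ is a basis of $\mathfrak v$ with weights $d_i\ge1$. Put $\sigma=\min_i v(y_i)/d_i$. Then $Y\in\fg^*(L')_{-\sigma\rho^\vee,\sigma}$, and it remains to prove $\sigma>-s$.

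Suppose not, and take an algebraic element $z$ with $v(z)=-\sigma\ge s$. Then $zX$ is conjugate to an integral element with nilpotent reduction, namely a multiple of $\overline X$. It is also conjugate to an integral point of $\Sigma$ whose reduction differs from $\omega$. That reduction is not nilpotent, by Lemma~\ref{kostant}(b). By \cite[Theorem 1]{Ses}, some homogeneous $\bG$-invariant polynomial of positive degree over $\Z_p$ does not vanish at it. The value of this polynomial at $zX$ is then both a unit and a non-unit, a contradiction.

(iii) Take $L=F$. The orbit $O=\bN\omega$ over $k_F$ is closed and smooth, and $\mathbb G_m$ contracts it to $\omega$. So it is an affine space with positive weights $w_i'$. So is $\bN$, with weights $w_i$. By Lemma~\ref{kostant}, the equivariant map $\bN\to O$ is bijective on geometric points and inseparable. Its degree $\prod w_i'/\prod w_i$ is therefore a positive power of $p$.

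Hence some power $m$ of $p$ divides more of the $w_i'$ than of the $w_i$. The fixed locus $O^{\mu_m}$ of the group scheme $\mu_m$ then has more $k_F$-points than $\bN^{\mu_m}$. Choose $\overline X=g\omega\in O^{\mu_m}(k_F)$ with $g\notin\bN^{\mu_m}$. It is supported in heights congruent to $1$ modulo $m$. So it comes from a type $(x,X)$ of depth $1/m$ at $x=\rho^\vee/m$.

Suppose that a cocharacter of $\bH$ contracts $\overline X$ to $0$. Then $\overline X$ vanishes on the Lie algebra of a Borel subgroup of $\bG$ which contains a maximal torus of $\bH$. Such a Borel subgroup is fixed by $\mu_m$. By Lemma~\ref{kostant}(b) this forces $g\in\bN^{\mu_m}$, which is false.

So the type is nondegenerate, and any irreducible $\pi$ containing it has depth $1/m$ \cite[\S4 and Theorem 5.2]{MP1}. Since $\overline X$ is nilpotent, Theorem~\ref{main} gives $\dep(\lambda_G(\pi))<1/m$.
\end{proof}

\subsection{Weil-restricted groups}

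\begin{thm}\label{weil}
Let $E/F$ be a finite Galois extension, $G$ a tame $E$-group, and $M=\fR_{E/F}G$. For every $\pi\in\Pi(M,F)$,
\[
\dep(\lambda_M(\pi))\le\varphi_{E/F}\big(e(E/F)\cdot\dep(\pi)\big).
\]
The inequality is strict if and only if $\iota^*\pi$ has positive depth and contains a type $(x,X)$ of that depth with $\overline X$ nilpotent. Equality holds for all $\pi$ if $p$ is not a torsion prime of $G^\vee$. When $G$ is split, this condition is also necessary.
\end{thm}

\begin{proof}
By \cite[IX.6.3]{FS}, the Shapiro isomorphism carries $\lambda_M(\pi)$ to $\lambda_G(\iota^*\pi)$. By \cite[\S2 and Appendix A]{AP},
\[
\dep(\lambda_M(\pi))=\varphi_{E/F}\big(\dep(\lambda_G(\iota^*\pi))\big),\qquad\dep(\iota^*\pi)=e(E/F)\cdot\dep(\pi).
\]
As $\varphi_{E/F}$ is strictly increasing, the result follows from Theorems~\ref{main} and~\ref{primes}.
\end{proof}

\subsection{Wildly ramified groups}

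\begin{thm}\label{wild}
Let $G$ be a connected reductive $F$-group, split by a finite Galois extension $L/F$ with ramification index $e$ and largest lower break $b$. If $p=2$, assume that the relative root system of $G$ over $F^\ur$ is reduced. Then for every $\pi\in\Pi(G,F)$,
\[
\dep(\lambda_G(\pi))\le\varphi_{L/F}\big(\max(b,\ e\cdot\dep(\pi))\big).
\]
\end{thm}

\begin{proof}
Let the depth of $\pi$ be attained at $x\in\sB(G,F)\subset\sB(G,L)^\Gamma$. Let $s>\max(b,e\cdot\dep(\pi))$ be rational. Let $G(F)^0$ be the kernel of the Kottwitz homomorphism. We claim that
\[
J_s\cap G(F)^0\subset G(F)_{x,s/e}.
\]
Work over $F^\ur$, where $G$ is quasi-split. An element of $J_s$ factors uniquely into a toral component and components in the relative root groups. Each component is rational and lies in $G(L^\ur)_{x,s}$.

For a non-multipliable root, the filtration of the root group is by definition induced from $L^\ur$. For a multipliable root $\alpha$, the root group consists of the pairs $(y,z)$ with $z+\bar z=y\bar y$. Here $p$ is odd, and the two factors of
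\[
(y,z)=(y,y\bar y/2)\,(0,z-y\bar y/2)
\]
lie in the required filtration subgroups for $\alpha$ and $2\alpha$. Finally, the toral component is bounded and is killed by the Kottwitz homomorphism of $G$. So it lies in the parahoric subgroup of the torus, hence in its filtration subgroup of index $s/e$. This proves the claim.

Thus the finite abelian group $J_s/(J_s\cap G(F)^0)$ acts on a nonzero subspace of $\pi$. Extend one of its eigencharacters to a character $\chi$ of $G(F)/G(F)^0$. Then $\pi\otimes\chi^{-1}$ has a nonzero $J_s$-fixed vector. On a $z$-extension of $G$, the character $\chi$ factors through a torus and has an unramified parameter. So the twist does not change the restriction of $\lambda_G(\pi)$ to inertia \cite[Theorem I.9.6]{FS}.

By Theorem~\ref{upper} with $X=0$, the cocycle of $\lambda_G(\pi)$ is trivial on $W_L^s=W_F^{\varphi_{L/F}(s)}$. Now let $s$ decrease.
\end{proof}

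By Theorem~\ref{weil}, this bound is attained for $\fR_{L/F}\GL_n$ by every $\pi$ with $e\cdot\dep(\pi)\ge b$.

\begin{thebibliography}{ABPS}

\bibitem[AS]{AS} A. Abbes, T. Saito, Ramification of local fields with imperfect residue fields, Amer. J. Math. 124 (2002).

\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, Depth and the local Langlands correspondence, Arbeitstagung Bonn 2013, Progr. Math. 319, Birkh\"auser, 2016.

\bibitem[AP]{AP} A.-M. Aubert, R. Plymen, Comparison of the depths on both sides of the local Langlands correspondence for Weil-restricted groups, with an appendix by J. Fintzen, arXiv:2007.00946.

\bibitem[CDT]{CDT} T.-H. Chen, S. DeBacker, C.-C. Tsai, Langlands parameters for Moy--Prasad types, arXiv:2509.07780.

\bibitem[Co]{Co} S. Cotner, Modular functoriality for finite groups, arXiv:2609.17060.

\bibitem[CF]{CF} S. Cotner, T. Feng, Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization, arXiv:2609.16387.

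\bibitem[DL]{DL} J.-F. Dat, T. Lanard, Depth zero representations over $\overline\Z[1/p]$, preprint, 2022.

\bibitem[EX]{EX} A. Eteve, C. Xue, Nearby cycles commute with proper direct image on stacks of shtukas, arXiv:2409.16474.

\bibitem[FS]{FS} L. Fargues, P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.

\bibitem[Ful]{Ful} W. Fulton, Intersection theory, 2nd ed., Springer, 1998.

\bibitem[GHS]{GHS} W. T. Gan, M. Harris, W. Sawin, Local parameters of supercuspidal representations, with an appendix by R. Beuzart-Plessis, Forum Math. Pi 12 (2024).

\bibitem[GaL]{GaL} S. Gaussent, P. Littelmann, LS galleries, the path model, and MV cycles, Duke Math. J. 127 (2005).

\bibitem[GL]{GL} A. Genestier, V. Lafforgue, Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale, arXiv:1709.00978.

\bibitem[Gle]{Gle} I. Gleason, Specialization maps for Scholze's category of diamonds, preprint, 2020.

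\bibitem[Hub]{Hub} R. Huber, \'Etale cohomology of rigid analytic varieties and adic spaces, Vieweg, 1996.

\bibitem[KL]{KL} K. Kedlaya, R. Liu, Relative $p$-adic Hodge theory: foundations, Ast\'erisque 371 (2015).

\bibitem[Ko]{Ko} B. Kostant, On Whittaker vectors and representation theory, Invent. Math. 48 (1978).

\bibitem[Laf]{Laf} V. Lafforgue, Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, J. Amer. Math. Soc. 31 (2018).

\bibitem[LH]{LH} S. D. Li-Huerta, On close fields and the local Langlands correspondence, arXiv:2407.07063.

\bibitem[Mi]{Mi} M. Mishra, Depth preservation and close-field transfer in the local Langlands correspondence, arXiv:2509.04997.

\bibitem[MiPa]{MiPa} M. Mishra, B. Pattanayak, A note on depth preservation, arXiv:1903.10771.

\bibitem[MP1]{MP1} A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. 116 (1994).

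\bibitem[MP2]{MP2} A. Moy, G. Prasad, Jacquet functors and unrefined minimal $K$-types, Comment. Math. Helv. 71 (1996).

\bibitem[NP]{NP} B. C. Ng\^o, P. Polo, R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique, J. Algebraic Geom. 10 (2001).

\bibitem[Oi]{Oi} M. Oi, Depth-preserving property of the local Langlands correspondence for quasi-split classical groups in large residual characteristic, Manuscripta Math. (2023).

\bibitem[PZ]{PZ} G. Pappas, X. Zhu, Local models of Shimura varieties and a conjecture of Kottwitz, Invent. Math. 194 (2013).

\bibitem[Sch]{Sch} P. Scholze, \'Etale cohomology of diamonds, arXiv:1709.07343.

\bibitem[Ser]{Ser} J.-P. Serre, Local fields, Springer, 1979.

\bibitem[Ses]{Ses} C. S. Seshadri, Geometric reductivity over arbitrary base, Adv. Math. 26 (1977).

\bibitem[Spr]{Spr} T. A. Springer, Some arithmetical results on semi-simple Lie algebras, Publ. Math. IH\'ES 30 (1966).

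\bibitem[St]{St} R. Steinberg, Torsion in reductive groups, Adv. Math. 15 (1975).

\bibitem[Yu]{Yu} J.-K. Yu, On the local Langlands correspondence for tori, Ottawa lectures on admissible representations of reductive $p$-adic groups, Fields Inst. Monogr. 26, Amer. Math. Soc., 2009.

\end{thebibliography}

\end{document}
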